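\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\defi}{\operatorname{def}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\sd}{\mathbin{\triangle}}
\renewcommand{\paragraph}[1]{\smallskip\noindent\textbf{#1}}

\title{Metric TSP in Nearly Linear Work and Polylogarithmic Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic goal for a parallel algorithm on an $m$-edge graph is to use $\tilde O(m)$ work and polylogarithmic depth at the same time. Within these bounds, the metric traveling salesman problem (TSP) can be approximated to a factor of $2$, and its Held--Karp relaxation can be solved to a factor of $1+\eps$. It was not known how to find a tour of ratio below $2$ within the same bounds. The obstacle is the parity correction in the algorithm of Christofides and Serdyukov, which is a minimum-cost perfect matching problem in a general graph. In this paper, we remove this obstacle. For every constant $\eps>0$, we solve the following problems with $\tilde O(m)$ work and polylogarithmic depth.

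\begin{description}
\item[Traveling Salesman Tours:] A randomized algorithm finds a tour of cost at most $3/2+\eps$ times the Held--Karp bound, in the shortest-path metric of any weighted graph. It rests on a proof that sampling the edges of a fractional tour independently, at a constant rate, leaves a cheap parity correction.

\item[$T$-Joins:] A deterministic algorithm finds a $T$-join whose cost exceeds the optimum by at most $\eps$ times the total edge cost. It rests on a decomposition of an arbitrary graph into pieces of polylogarithmic radius with at most two terminals each. A consequence is a $(1+\eps)$-approximation for the Chinese postman problem.
\end{description}
\end{abstract}

\section{Introduction}\label{sec:intro}

Parity correction turns a connected graph into an Eulerian one at the least cost. It solves the Chinese postman problem~\cite{EJ73}, and it is the main step in the classical approximation algorithms for metric TSP~\cite{Chr76,Ser78}, for its path version~\cite{Hoo91}, and for 2-edge-connected spanning multigraphs~\cite{FJ82}. Formally, let $\partial J$ be the set of nodes of odd degree in an edge set $J$. A \emph{$T$-join} is an edge set $J$ with $\partial J=T$. The algorithm of Christofides and Serdyukov takes a minimum spanning tree $M$ and adds a cheapest $\partial M$-join. The result is a tour of at most $3/2$ times the optimal cost.

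We study this algorithm on a PRAM, where the \emph{work} is the total number of operations and the \emph{depth} is the parallel time. The input is a connected undirected graph $G=(V,E)$ with $n$ nodes, $m$ edges, and positive integer costs $c$ of $O(\log n)$ bits. A \emph{tour} is a closed walk that visits every node. By shortcutting, it yields a Hamiltonian cycle of no larger cost in the shortest-path metric. Let $\cut(S)$ be the set of edges leaving $S$. The \emph{Held--Karp bound} can be written as~\cite{GB93}
\[
\LP=\min\{\,c(x) : x\in\mathbb R_{\ge0}^E,\ x(\cut(S))\ge2 \text{ for all }\emptyset\ne S\subsetneq V\,\},
\]
where $c(x)=\sum_e c_ex_e$. We call a vector \emph{feasible} if it satisfies these constraints. Every tour costs at least $\LP$.

Doubling a minimum spanning tree gives ratio $2$ with $\tilde O(m)$ work and polylogarithmic depth.\footnote{$\tilde O(\cdot)$ hides polylogarithmic factors. W.h.p.\ means with probability $1-1/n^{\Omega(1)}$.} Ratio $3/2$ is attainable in polylogarithmic depth by algebraic matching algorithms~\cite{MVV87}, but with work that is a large polynomial. Chekuri and Quanrud approximated $\LP$ in nearly linear sequential time, and asked for faster algorithms with ratio $3/2$~\cite{CQ17}. They later obtained ratio $3/2+\eps$ in sequential time $\tilde O(m/\eps^2+n^{1.5}/\eps^3)$~\cite{CQ18}, which is the best published bound that we know of. Its second term comes from weighted matching~\cite{GT91}. The recent almost-linear algorithm for matching in general graphs~\cite{OAI26} is sequential and concerns the unweighted problem. In the parallel setting, Koh, Weinstein, and Yingchareonthawornchai~\cite{KWY25} solved the relaxation to a factor of $1+\eps$ with nearly linear work and polylogarithmic depth.

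Thus the relaxation can be solved efficiently in parallel, but to our knowledge no equally efficient rounding beats the factor $2$. We give such a rounding. Our results are the following.

\paragraph{Traveling Salesman Tours:} We match the ratio of Christofides and Serdyukov up to $\eps$.

\begin{theorem}\label{thm:tsp}
For every $\eps\in(0,1/2]$, there is a randomized algorithm that finds a tour of cost at most $(3/2+\eps)\LP$ w.h.p., using $m\Lambda$ work and $\Lambda$ depth, where
\[
\Lambda=(\eps^{-1}\log n)^{O(\eps^{-4}\log^2(1/\eps))}.
\]
\end{theorem}

For constant $\eps$ this is $\tilde O(m)$ work and polylogarithmic depth. The exponent of the logarithm depends on $\eps$. The same bounds give ratio $5/3+\eps$ for path TSP and ratio $3/2+\eps$ for 2-edge-connected spanning multigraphs (Corollary~\ref{cor:variants}).

\paragraph{$T$-Joins:} Let $\tau(G,T)$ be the minimum cost of a $T$-join in $G$. The \emph{excess} of a $T$-join $J$ is $c(J)-\tau(G,T)$.

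\begin{theorem}\label{thm:join}
For every $\eps\in(0,1/2]$, there is a deterministic algorithm that, given a connected graph with $m\ge2$ edges and a node set $T$ of even size, finds a $T$-join of excess at most $\eps\,c(E)$. It uses $m\Lambda'$ work and $\Lambda'$ depth, where $\Lambda'=(\eps^{-1}\log m)^{O(\eps^{-1}\log(1/\eps))}$.
\end{theorem}

This gives a $(1+\eps)$-approximation for the Chinese postman problem (Corollary~\ref{cor:postman}). To apply Theorem~\ref{thm:join} to TSP, we need a subgraph whose total cost is only a constant multiple of $\LP$, and which still contains a cheap join. Theorem~\ref{thm:light} shows that independent sampling produces one.

\subsection{Technical Overview}

\paragraph{$T$-Joins:} A $T$-join is a perfect matching in a gadget graph~\cite{BKVZ99}. An approximate matching, which can be found efficiently in parallel~\cite{HS23}, leaves a few nodes with the wrong parity. If the graph has small radius, then each of them can be repaired cheaply (Lemma~\ref{lem:shallow}). In a long and thin graph this fails, since repairing two nodes may cost as much as the whole join.

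We therefore decompose the graph (Lemma~\ref{lem:blocks}). We run a BFS of polylogarithmic depth from a sparse set of sources, as in~\cite{UY91}, and cut the graph at every $L$-th level. Two nodes on a cut level are identified if they are connected within the $\ell$ levels below it. Shifted BFS levels go back to Baker~\cite{Bak94}, and Klein~\cite{Kle08} contracted such levels in a light subgraph to approximate planar TSP. In a general graph this does not lead to small treewidth. We use a different observation: the number of identified classes can only decrease as $\ell$ grows, so there is a scale at which it hardly changes. At that scale, the pieces that do not have exactly one terminal below and one above are cheap to collapse. A piece with two terminals has only two parity states, so it can be replaced by a single edge.

This halves the number of edges, and we recurse $O(\log m)$ times. The error of a round is charged to the decrease of the total edge cost in that round. The errors then telescope, which is what keeps the radius of the pieces polylogarithmic.

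\paragraph{Traveling Salesman Tours:} Wolsey~\cite{Wol80} observed that half of a feasible vector $x$ dominates a convex combination of $T$-joins. Chekuri and Quanrud~\cite{CQ18} compute the join in a cut sparsifier of $x$. The edges of that sparsifier may cost $\Theta(\log n)\cdot\LP$ in total, which is too much for Theorem~\ref{thm:join}. We sample at a constant rate, and then some cuts are far from preserved.

Karlin, Klein, Oveis Gharan, and Zhang~\cite{KKOZ22} showed how to repair all deficient cuts in a union of random spanning trees, by doubling edges that cross such a cut alone in their tree. Their argument needs trees with negatively correlated edges. The nearly linear time sampler for such trees with prescribed marginals~\cite{CQT21} makes its exchanges one after another. We show that no such sampler is needed. An independent sample can be completed cheaply to many disjoint spanning trees (Lemma~\ref{lem:trees}), and their repair applies to these trees. The trees and the repair appear only in the analysis.

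\subsection{Paper Organization}

Section~\ref{sec:join} proves Theorem~\ref{thm:join} and applies it to the Chinese postman problem. Section~\ref{sec:tsp} constructs the light subgraph and proves Theorem~\ref{thm:tsp}, followed by its applications. Section~\ref{sec:conclusion} lists the questions that remain open.

\section{$T$-Joins}\label{sec:join}

In this section, graphs may have parallel edges and edges of cost zero, and loops are discarded. Sorting, connected components, minimum spanning forests, subtree sums, and Euler tours take nearly linear work and polylogarithmic depth deterministically~\cite{JaJ92,AV84}. We use the following consequence repeatedly. If every component of $(V,F)$ contains an even number of nodes of $U$, then a $U$-join inside $F$ can be found within these bounds. It consists of those edges of a rooted spanning forest that have an odd number of nodes of $U$ below them.

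\subsection{A Simple Algorithm for Graphs of Small Radius}

We rely on the following result of Huang and Su.

\begin{fact}[\cite{HS23}]\label{fact:mwm}
A $(1-\gamma)$-approximate maximum-weight matching of a general graph with $m$ edges and polynomially bounded integer weights can be found deterministically in $\poly(1/\gamma,\log m)$ depth with $O(m)$ processors.
\end{fact}

\begin{lemma}\label{lem:shallow}
Let $G$ have $N$ edges of unit cost. Suppose that each component contains an even number of nodes of $T$, and has a given root within distance $\rho\ge1$ of all its nodes. For $\delta\in(0,1)$, a $T$-join of excess at most $\delta N$ can be found with $N\cdot\poly(\rho,1/\delta,\log N)$ work and $\poly(\rho,1/\delta,\log N)$ depth.
\end{lemma}

\begin{proof}
Replace each node $v$ of degree $d\ge1$ by the following gadget. It has a \emph{port} $h_i$ for the $i$-th edge at $v$, and an edge $a_ib_i$ on two new nodes for each $i<d$. The set $K_i=\{b_{i-1},h_i,a_i\}$, with undefined nodes omitted, is made a clique. If necessary, we add one more node to the clique $K_1$, so that the gadget has an odd number of nodes exactly when $v\in T$.

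If we delete some ports and an even number of nodes remains, then the rest of the gadget has a perfect matching. Indeed, use the edge $a_ib_i$ exactly when an odd number of nodes remains in $K_1\cup\dots\cup K_i$. Each clique is then left with an even number of unmatched nodes.

For each edge of $G$, join its two ports by an edge of weight $2\rho-1$. All edges inside gadgets have weight $2\rho$. The resulting graph has $\nu\le6N$ nodes and $O(N)$ edges. Consider a matching that leaves $s$ nodes unmatched, and whose edges between gadgets correspond to $J\subseteq E$. Its weight is
\[
w=\rho(\nu-s)-|J|.
\]
A minimum $T$-join extends to a perfect matching, of weight $\rho\nu-\tau(G,T)$. So Fact~\ref{fact:mwm} with $\gamma=\delta/(6\rho)$ finds a matching with $w\ge\rho\nu-\tau(G,T)-\delta N$. That is, $|J|+\rho s\le\tau(G,T)+\delta N$.

By parity, the gadget of every node in $\partial J\sd T$ contains an unmatched node, so $|\partial J\sd T|\le s$. The $(\partial J\sd T)$-join inside a BFS forest from the roots has at most $\rho s$ edges. Its symmetric difference with $J$ is the desired $T$-join.
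\end{proof}

\subsection{Decomposition into Blocks}

Fix parameters $\delta\le\eta\le1/8$ such that $1/\delta$ and $1/\eta$ are positive integers, and set
\[
I=\lceil\log_{1+\eta}(2/\delta)\rceil,\qquad
\ell_i=\delta^{-1}(1+1/\eta)^i\quad(0\le i\le I),\qquad
R=18\,\ell_I/\delta .
\]
We call a computation on an $N$-edge graph \emph{efficient} if it takes $N\cdot\poly(R,\log N)$ work and $\poly(R,\log N)$ depth.

\begin{lemma}\label{lem:blocks}
Let $G$ be a connected graph with $N>R$ edges. One can efficiently compute an integer $L$ with $1/(\delta\eta)\le L\le R$, an edge set $F$, and a graph $\hat G$. The graph $\hat G$ arises from $G$ by identifying nodes, and any two identified nodes are connected in $(V,F)$. Some nodes of $\hat G$ are marked as \emph{terminals}, and its edges are partitioned into connected subgraphs called \emph{blocks}, such that:
\begin{enumerate}
\item Every block has one or two terminals, and every non-terminal lies in exactly one block.
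\item Every block has a terminal that is within distance $L$, inside the block, of all its nodes.
\item The number $\beta$ of blocks with two terminals satisfies $|F|+11\eta L\beta\le11\eta N+2\delta N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Walk around a spanning tree, and take the node at every $R$-th step as a \emph{source}, beginning with the first node. There are $n_0\le2N/R+1\le3N/R$ sources, and every node is within distance $R$ of one. Let $V_t$ be the set of nodes at distance $t$ from the sources, for $0\le t\le h$, where $h\le R$ is the largest distance. Let $n_t=|V_t|$. Each node outside $V_0$ has a \emph{parent edge} to the level below it. Hence $\sum_{t\ge1}n_t\le N$.

\paragraph{Choosing the Scale.} For $1\le t\le h$, let $G_\ell(t)$ be the subgraph induced by the levels from $\max\{0,t-\ell\}$ to $t$. Let $\sigma_\ell(t)$ be the number of its components that meet $V_t$, and let $S(\ell)=\sum_{t=1}^h\sigma_\ell(t)$. Then $0\le S(\ell)\le N$, and $S$ is non-increasing.

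The numbers $\Delta_i=N-S(\ell_i)+\delta N$ lie between $\delta N$ and $(1+\delta)N$. Since $(1+\eta)^I\ge2/\delta$, some $i<I$ has $\Delta_{i+1}\le(1+\eta)\Delta_i$. Put $\ell=\ell_i$, $L=\ell/\eta$, and $D=N-S(\ell)$. Then $\ell+L=\ell_{i+1}$, and
\begin{equation}\label{eq:stable}
S(\ell)-S(\ell+L)\le\eta(D+\delta N).
\end{equation}

Fix a shift $z\in\{1,\dots,L\}$. The \emph{cut levels} are $0$ and the levels $t\in[1,h]$ with $t\equiv z\pmod L$. Let
\[
a=\sum_t\sigma_\ell(t),\qquad b=\sum_t\sigma_{\ell+L}(t),
\]
where both sums range over the positive cut levels. For a uniformly random shift, $\E[a]=S(\ell)/L$ and $\E[b]=S(\ell+L)/L$.

\paragraph{First Identification.} For each positive cut level $t$, identify the nodes of $V_t$ that lie in the same component of $G_\ell(t)$. The resulting $a$ nodes and the $n_0$ sources are the terminals. For each such component that has at least two nodes in $V_t$, put a spanning tree of it into an edge set $F_0$.

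We bound the number $f(t)$ of edges that level $t$ contributes if it is a cut level. A component $K$ that meets $V_t$ meets every level of $G_\ell(t)$, because of the parent edges. If $|K\cap V_t|\ge2$, then
\[
|K|-1\le\sum_{s=\max\{0,t-\ell\}}^{t}\bigl(|K\cap V_s|-1\bigr)+\ell\,\bigl(|K\cap V_t|-1\bigr).
\]
The right-hand side is also non-negative when $|K\cap V_t|=1$. Define $n_s=n_0$ for $s<0$, and note that $\sigma_\ell(t)\le n_0$ for $t\le\ell$. Summing over the components that meet $V_t$ gives
\[
f(t)\le\sum_{j=0}^{\ell}\bigl(n_{t-j}-\sigma_\ell(t)\bigr)+\ell\,\bigl(n_t-\sigma_\ell(t)\bigr).
\]
For $0\le j\le\ell$ we have $\sum_{t=1}^hn_{t-j}\le N+jn_0$. Therefore $\sum_{t=1}^hf(t)\le(\ell+1)(D+\ell n_0)+\ell D\le3\ell D+2\ell^2n_0$. Dividing by $L$, we obtain
\begin{equation}\label{eq:F0}
\E|F_0|\le3\eta D+2Ln_0 .
\end{equation}

\paragraph{Blocks.} A \emph{strip} is the subgraph, after the first identification, induced by the levels from one cut level to the next, both included. The last strip runs from the last cut level to level $h$. An edge inside a positive cut level has become a loop, and every other edge lies in exactly one strip. The blocks are the components of the strips. For now, we also count components without edges as blocks.

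Let a block have $p$ \emph{lower} terminals, on the bottom level of its strip, and $q$ \emph{upper} terminals, on the next cut level. Blocks of the last strip have $q=0$. By following parent edges, every node of a block reaches a lower terminal in at most $L$ steps, so $p\ge1$. A source is a lower terminal of one block. Every other terminal is a lower terminal of one block and an upper terminal of another. Hence
\begin{equation}\label{eq:count}
\sum_{\text{blocks}}(p+q)=2a+n_0 .
\end{equation}

Consider the strip that ends at a positive cut level $t$. The nodes merged into any of its terminals are connected in $G_{\ell+L}(t)$. So two nodes of $V_t$ whose terminals lie in the same block of this strip are connected in $G_{\ell+L}(t)$. It follows that at least $\sigma_{\ell+L}(t)$ of its blocks have $q\ge1$. In total, at least $b$ blocks have $q\ge1$.

\paragraph{Second Identification.} Call a block \emph{bad} if $(p,q)\ne(1,1)$. We identify all terminals of each bad block, and connect them by edges of the block as follows. Choose one parent edge for each node of the block that is not a lower terminal. These edges form $p$ trees of height at most $L$. Since the block is connected, $p-1$ further edges connect the trees. Put these edges into a set $F_1$, together with the tree paths from their ends, and from the upper terminals, down to the roots. The block contributes at most
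\[
(2L+1)(p-1)+Lq\le L\bigl(3(p-1)+q\bigr)
\]
edges. This is at most $4L(p+q-2)$ if $q\ge1$, because then $p+q\ge3$. It is at most $4Lp$ if $q=0$. The blocks that are not bad have $p+q-2=0$. By \eqref{eq:count}, we get $|F_1|\le4L(2a+n_0-2b)$, and then \eqref{eq:stable} gives
\begin{equation}\label{eq:F1}
\E|F_1|\le8\eta(D+\delta N)+4Ln_0 .
\end{equation}

Let $\hat G$ be the graph after both identifications, let $F=F_0\cup F_1$, and drop the blocks without edges. Identified nodes are connected in $(V,F)$. Property~1 holds by construction. Property~2 holds because all lower terminals of a block are now a single node.

A block with two terminals is not bad, so it had an upper terminal, and thus $\beta\le a$. We have $6Ln_0\le18LN/R\le\delta N$ and $8\eta\le1$. Adding \eqref{eq:F0} and \eqref{eq:F1}, and using $\E[La]=N-D$, we obtain
\[
\E\bigl[\,|F|+11\eta La\,\bigr]\le11\eta D+2\delta N+11\eta(N-D)=11\eta N+2\delta N .
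\]
So some shift satisfies Property~3.

The BFS has at most $R$ steps. For each $i$, the graphs $G_{\ell_i}(t)$ have total size $O(RN)$, so all values $S(\ell_i)$ are computed efficiently by connected components. We then try all $L$ shifts in parallel.
\end{proof}

\subsection{Shrinking the Instance}

We now replace each block with two terminals by one edge, and remove the other blocks.

\begin{lemma}\label{lem:round}
Let $G$ be a connected graph with $N$ edges of unit cost, and let $|T|$ be even. One can efficiently compute a connected graph $G'$ with non-negative integer costs $c'$ of total $W'$, and a node set $T'$ of even size, such that:
\begin{enumerate}
\item $G'$ has at most $2\delta\eta N$ edges, and $W'\le(1+\delta/\eta)N$.
\item Any $T'$-join of excess $\xi$ in $G'$ can be turned efficiently into a $T$-join in $G$ of excess at most $\xi+11\eta(N-W')+4\delta N$.
\end{enumerate}
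\end{lemma}

\begin{proof}
If $N\le R$, let $G'$ be a single node and use Lemma~\ref{lem:shallow} with $\rho=R$. Otherwise apply Lemma~\ref{lem:blocks}. Let $\hat T$ consist of the nodes of $\hat G$ that represent an odd number of nodes of $T$. A $T$-join of $G$ becomes a $\hat T$-join of $\hat G$, so $\tau(\hat G,\hat T)\le\tau(G,T)$.

Call an edge set $J$ of a block $Q$ \emph{admissible} if $\partial J$ agrees with $\hat T$ on the non-terminals of $Q$. Since $|\partial J|$ is even, $\partial J$ has one possible value if $Q$ has one terminal. If $Q$ has two terminals $u$ and $v$, there are two possible values, and they differ by $\{u,v\}$. Take a separate copy of $Q$ for each value, and apply Lemma~\ref{lem:shallow} with $\rho=L$ to the disjoint union of all these copies. This gives a join for each block and each value. Their excesses, each measured within its own block, sum to at most $2\delta N$.

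A block $Q$ with two terminals contains a $u$--$v$ path $P$ of at most $L$ edges. If the sizes of its two joins differ by more than $L$, replace the larger join by the symmetric difference of the smaller one with $P$. This only reduces its excess. We can now name the two joins $J_Q$ and $J'_Q$ so that $0\le|J'_Q|-|J_Q|\le L$. For a block with one terminal, $J_Q$ denotes its only join.

The nodes of $G'$ are the terminals. For each block $Q$ with two terminals, $G'$ has an edge $e_Q$ between them, of cost $|J'_Q|-|J_Q|$. The graph $G'$ is connected because $\hat G$ is. It has $\beta$ edges, and $W'\le L\beta$. Property~3 of Lemma~\ref{lem:blocks} gives $L\beta\le(1+\delta/\eta)N\le2N$. Since $L\ge1/(\delta\eta)$, the first claim follows.

Let $J_0=\bigcup_QJ_Q$ and $T'=\hat T\sd\partial J_0$. The set $T'$ consists of terminals. For $X\subseteq E(G')$, let $\hat J(X)$ arise from $J_0$ by replacing $J_Q$ with $J'_Q$ whenever $e_Q\in X$. Then
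\[
\partial\hat J(X)=\partial J_0\sd\partial X,\qquad|\hat J(X)|=|J_0|+c'(X).
\]
So $\hat J(X)$ is a $\hat T$-join exactly when $X$ is a $T'$-join.

A minimum $\hat T$-join is admissible in every block. Choose $X$ so that $\hat J(X)$ has the same odd nodes as this join within every block. Then $X$ is a $T'$-join, and
\[
|J_0|+\tau(G',T')\le|\hat J(X)|\le\tau(\hat G,\hat T)+2\delta N\le\tau(G,T)+2\delta N .
\]
Consequently, for any $T'$-join $X$ of excess $\xi$, the set $\hat J=\hat J(X)$ has at most $\tau(G,T)+\xi+2\delta N$ edges.

Regard $\hat J$ as an edge set of $G$, and let $U=\partial\hat J\sd T$ there. Each node of $\hat G$ represents an even number of nodes of $U$. So each component of $(V,F)$ contains an even number of them, and $F$ contains a $U$-join. Its symmetric difference with $\hat J$ is a $T$-join of excess at most $\xi+2\delta N+|F|$. Finally, $|F|\le11\eta(N-L\beta)+2\delta N\le11\eta(N-W')+2\delta N$.
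\end{proof}

\subsection{The Recursive Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:join}]
Let $r=\lfloor\log_2m\rfloor+1$, $\eta=1/\lceil14/\eps\rceil$, and $\delta=\eta/(4r)$. We construct a sequence of instances, beginning with the input. Let instance $i$ have $m_i$ edges of total cost $W_i$. If $W_i=0$, then any join is optimal, and we stop.

Otherwise let $u=\delta W_i/m_i$, and replace each edge $e$ by a path of $\lfloor c_e/u\rfloor+1$ unit edges. The new graph has $N$ edges, where
\[
N\le2m_i/\delta,\qquad uN\le(1+\delta)W_i .
\]
A join contains all or none of each path, so the joins of the two graphs correspond. If a unit edge is valued at $u$, the cost of each join goes up by an amount between $0$ and $\delta W_i$. Apply Lemma~\ref{lem:round}, and let instance $i+1$ be $G'$ with costs $uc'$. The factor $u$ matters only for the analysis, so the algorithm works with integers throughout.

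We have $m_{i+1}\le4\eta m_i\le m_i/2$, so there are at most $r$ rounds. Also
\[
W_{i+1}\le(1+\delta)(1+\delta/\eta)W_i\le\Bigl(1+\frac1{2r}\Bigr)W_i ,
\]
so $W_i\le2W_0$ for all $i$. Let $\xi_i$ be the excess of the join obtained for instance $i$ on the way back. By Lemma~\ref{lem:round},
\begin{align*}
\xi_i&\le\xi_{i+1}+\delta W_i+11\eta(uN-W_{i+1})+4\delta uN\\
&\le\xi_{i+1}+11\eta(W_i-W_{i+1})+6\delta W_i ,
\end{align*}
where we used $\eta\le1/28$. Summing over the rounds gives
\[
\xi_0\le11\eta W_0+12r\delta W_0=14\eta W_0\le\eps\,c(E).
\]

Every round is efficient. Since $I=O(\eta^{-1}\log(1/\delta))$, we have $R=(1/\delta)^{O(\eta^{-1}\log(1/\eta))}$. With $1/\delta=O(\eps^{-1}\log m)$, this gives the stated work and depth.
\end{proof}

\paragraph{Applications.} A cheapest closed walk that traverses every edge has cost $c(E)+\tau(G,\partial E)$~\cite{EJ73}. Adding the $\partial E$-join of Theorem~\ref{thm:join} to $E$ and taking an Euler tour gives the following.

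\begin{corollary}\label{cor:postman}
For every constant $\eps>0$, the Chinese postman problem in undirected graphs can be approximated deterministically to a factor of $1+\eps$, with $\tilde O(m)$ work and polylogarithmic depth.
\end{corollary}

\section{Traveling Salesman Tours}\label{sec:tsp}

We use the following known results. For a partition $\mathcal P$ of the nodes, let $\cut(\mathcal P)$ be the set of edges between different parts. We view a non-negative integer vector $Y$ as a multigraph with $Y_e$ copies of each edge $e$, and define
\[
\defi_t(Y)=\max_{\mathcal P}\ \bigl[t(|\mathcal P|-1)-Y(\cut(\mathcal P))\bigr].
\]

\begin{fact}[\cite{KWY25}]\label{fact:lp}
A feasible vector $x$ with $c(x)\le(1+\eps)\LP$ can be found w.h.p.\ with $m\cdot\poly(1/\eps,\log n)$ work and $\poly(1/\eps,\log n)$ depth.
\end{fact}

\begin{fact}[\cite{EJ73}]\label{fact:ej}
Let $y\ge0$ satisfy $y(\cut(S))\ge1$ for every $S$ with $|S\cap T|$ odd. Then the support of $y$ contains a $T$-join of cost at most $c(y)$.
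\end{fact}

\begin{fact}[Tutte, Nash-Williams, Edmonds; see~\cite{Sch03}]\label{fact:union}
In a multigraph $Y$ on $\nu$ nodes, the unions of $t$ edge-disjoint forests are the independent sets of a matroid of rank $t(\nu-1)-\defi_t(Y)$. Moreover, a vector $x\ge0$ dominates a convex combination of spanning trees if and only if $x(\cut(\mathcal P))\ge|\mathcal P|-1$ for all partitions $\mathcal P$.
\end{fact}

A feasible vector satisfies the last condition. In particular, a minimum spanning tree $M$ has $c(M)\le\LP$. We also use the standard tail bound for a Poisson variable $X$ of mean at least $\lambda>0$:
\begin{equation}\label{eq:poisson}
\Pr[X\le\lambda-s]\le\exp\bigl(-s^2/(2\lambda)\bigr)\qquad(s\ge0).
\end{equation}

\subsection{A Light Subgraph by Independent Sampling}

Fix $\eps\in(0,1/12]$. Let $t$ be the least positive integer with $\eps^2t/2\ge\ln(\mathrm e t/\eps)$, so that $t=O(\eps^{-2}\log(1/\eps))$. Let $k=1+\lceil1/\eps\rceil$ and $C=kt$.

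We first show that a sample at rate $t$ nearly contains $t$ disjoint spanning trees. Karger~\cite{Kar98} proved that a sample contains disjoint bases when the rate is logarithmic, and Alon et al.~\cite{AGP25} obtained related constant-rate results for unions of matroids. We give a direct proof. It describes each partition by a few sampled edges, as in sample compression~\cite{LW86}.

\begin{lemma}\label{lem:deficiency}
Let $x$ be feasible in a graph on $\nu$ nodes, and let the $Y_e$ be independent Poisson variables with means $tx_e$. Then $\E[\defi_t(Y)]\le2\eps t(\nu-1)$.
\end{lemma}

\begin{proof}
Let $r=\nu-1$, and assume $r\ge1$. By Fact~\ref{fact:union}, $x$ dominates a convex combination $z$ of spanning trees. Removing edges cannot decrease $\defi_t$, so we may assume that $Y_e$ has mean $tz_e$. We have $z(E)=r$, and $z(\cut(\mathcal P))\ge|\mathcal P|-1$ for every $\mathcal P$.

The parts of a partition that attains $\defi_t(Y)$ are connected in $Y$, since splitting a disconnected part increases the value. So this partition is the set $\mathcal P_\Phi$ of components of a spanning forest $\Phi$ in the support of $Y$. Hence, if $\defi_t(Y)>\eps tr$, then some forest $\Phi$ with at least two components satisfies both
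\[
Y_e\ge1\text{ for all }e\in\Phi,\qquad
Y(\cut(\mathcal P_\Phi))<t(|\mathcal P_\Phi|-1)-\eps tr .
\]

For a fixed $\Phi$, these two events concern disjoint sets of edges, so they are independent. The first has probability at most $\prod_{e\in\Phi}tz_e$. The second has probability at most $\exp(-\eps^2tr/2)$, by \eqref{eq:poisson} with $\lambda=t(|\mathcal P_\Phi|-1)\le tr$. A forest has at most $r$ edges, so
\[
\sum_\Phi\prod_{e\in\Phi}tz_e\le\sum_{j=0}^r\frac{(tr)^j}{j!}\le(\mathrm et)^r .
\]
Therefore $\Pr[\defi_t(Y)>\eps tr]\le(\mathrm et\cdot\mathrm e^{-\eps^2t/2})^r\le\eps$. Since $\defi_t(Y)\le tr$ always holds, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:trees}
Let $x$ be feasible in $G$, let $Y$ be as in Lemma~\ref{lem:deficiency}, and let $M$ be a spanning tree. There is a non-negative integer vector $Z$, supported on $M$ and determined by $Y$, such that $Y+Z$ contains $t$ edge-disjoint spanning trees and $\E[c(Z)]\le2\eps t\,c(M)$.
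\end{lemma}

\begin{proof}
Consider the matroid of Fact~\ref{fact:union} on the edges of $Y$ together with $t$ new copies of each edge of $M$. Its bases are unions of $t$ disjoint spanning trees. Take a maximal independent subset of $Y$. Extend it greedily to a basis, scanning the new copies in order of increasing cost. Let $Z$ count the copies that are added.

For $\theta\ge0$, let $M_\theta$ be the set of edges of $M$ of cost at most $\theta$. Let $G/M_\theta$ have $\nu_\theta$ nodes, and let $d_\theta$ be the value of $\defi_t(Y)$ in this contracted graph. There, $Y$ contains $t$ disjoint forests of total size $t(\nu_\theta-1)-d_\theta$. Adding a copy of $M_\theta$ to each of them gives $t$ disjoint forests in $G$, of total size $t(n-1)-d_\theta$. So the greedy procedure adds at most $d_\theta$ copies of cost greater than $\theta$.

Contraction preserves feasibility, so Lemma~\ref{lem:deficiency} applies to $G/M_\theta$. Since $\nu_\theta-1$ is the number of edges of $M$ of cost greater than $\theta$,
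\[
\E[c(Z)]\le\int_0^\infty\E[d_\theta]\,d\theta\le2\eps t\int_0^\infty(\nu_\theta-1)\,d\theta=2\eps t\,c(M).\qedhere
\]
\end{proof}

We now combine Lemma~\ref{lem:trees} with the repair step of~\cite{KKOZ22}.

\begin{theorem}\label{thm:light}
Let $x$ be feasible and let $M$ be a minimum spanning tree. Let $H$ consist of $M$ and of a sample that contains each edge $e$ independently with probability $\min\{1,Cx_e\}$. Then $\E[c(H)]\le(C+1)\,c(x)$, and every node set $T$ of even size satisfies
\[
\E[\tau(H,T)]\le(1/2+4\eps)\,c(x).
\]
\end{theorem}

\begin{proof}
The first bound follows from $c(M)\le c(x)$. For the second, let $Y^1,\dots,Y^k$ be independent copies of the vector $Y$ of Lemma~\ref{lem:deficiency}. An edge $e$ is in the support of their sum with probability $1-\exp(-Cx_e)\le\min\{1,Cx_e\}$. So we can couple them with $H$ in such a way that $H$ contains this support. Lemma~\ref{lem:trees} gives a vector $Z^i$ and disjoint spanning trees $A^i_1,\dots,A^i_t$ in $Y^i+Z^i$, all determined by $Y^i$. Moreover,
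\[
\E[c(Y^i+Z^i)]\le(1+2\eps)\,t\,c(x).
\]

Let $\lambda=2(k-1)t$. Deleting an edge $e$ from $A^i_j$ splits $V$ into two sides, and we let $S$ be one of them. Call the triple $(i,j,e)$ \emph{deficient} if
\[
\sum_{i'\ne i}Y^{i'}(\cut(S))<(1-\eps)\lambda .
\]
Given $Y^i$, this sum is a Poisson variable of mean at least $\lambda$. By \eqref{eq:poisson}, the triple is deficient with conditional probability at most $\exp(-\eps^2\lambda/2)\le\eps$.

Let $y$ be the vector $\sum_i(Y^i+Z^i)$ plus one copy of $e$ for each deficient triple $(i,j,e)$. It is supported on $H$, and
\[
\E[c(y)]\le(1+\eps)\sum_i\E[c(Y^i+Z^i)]\le(1+\eps)(1+2\eps)\,kt\,c(x).
\]

We claim that $y(\cut(S))\ge(1-\eps)\lambda$ for every nonempty $S\subsetneq V$. This is clear if $\sum_iY^i(\cut(S))\ge(1-\eps)\lambda$. Otherwise, whenever a tree $A^i_j$ has exactly one edge $e$ in $\cut(S)$, the triple $(i,j,e)$ is deficient. So each of the $kt$ trees, together with its extra copies, contributes at least $2$ to the cut. Hence $y(\cut(S))\ge2kt\ge\lambda$.

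Fact~\ref{fact:ej}, applied to $y/((1-\eps)\lambda)$, and the bound $k/(k-1)\le1+\eps$ now give
\[
\E[\tau(H,T)]\le\frac{(1+\eps)^2(1+2\eps)}{2(1-\eps)}\,c(x)\le\frac{1+7\eps}{2}\,c(x).\qedhere
\]
\end{proof}

\subsection{The Algorithm}

\begin{lemma}\label{lem:half}
For any given node set $T$ of even size, a $T$-join of cost at most $(1/2+\eps)\LP$ can be found w.h.p.\ within the bounds of Theorem~\ref{thm:tsp}.
\end{lemma}

\begin{proof}
We may assume $\eps\le1/12$, and it suffices to achieve $(1/2+7\eps)\LP$ and then rescale $\eps$. Compute a minimum spanning tree $M$, and a vector $x$ by Fact~\ref{fact:lp}. A \emph{trial} has two steps.
\begin{description}
\item[Step 1:] Sample the connected spanning subgraph $H$ of Theorem~\ref{thm:light}.
\item[Step 2:] Find a $T$-join $J$ in $H$ by Theorem~\ref{thm:join}, with accuracy $\eps'=\eps/(C+1)$.
\end{description}
We have $\E[c(J)]\le\E[\tau(H,T)]+\eps'\,\E[c(H)]\le(1/2+5\eps)\,c(x)$. By Markov's inequality, a trial has $c(J)\le(1/2+6\eps)\,c(x)$ with probability at least $\eps/(1/2+6\eps)\ge\eps$. We run $O(\eps^{-1}\log n)$ independent trials in parallel and keep the cheapest join. W.h.p.\ its cost is at most
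\[
(1/2+6\eps)(1+\eps)\LP\le(1/2+7\eps)\LP .
\]
Since $1/\eps'=O(\eps^{-4}\log(1/\eps))$, the work and depth follow from Theorem~\ref{thm:join} and Fact~\ref{fact:lp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tsp}]
Let $J$ be the join of Lemma~\ref{lem:half} for $T=\partial M$. The multigraph $M+J$ is connected and all its degrees are even. Its cost is at most $\LP+(1/2+\eps)\LP$. We output an Euler tour of it.
\end{proof}

\paragraph{Applications.} In path TSP, we are given two distinct nodes $s$ and $s'$, and we seek a cheapest walk from $s$ to $s'$ that visits every node. The first part of the next corollary is a parallel version of Hoogeveen's algorithm~\cite{Hoo91}.

\begin{corollary}\label{cor:variants}
For every constant $\eps>0$, the following can be found w.h.p.\ with $\tilde O(m)$ work and polylogarithmic depth: a $(5/3+\eps)$-approximation for path TSP, and a $(3/2+\eps)$-approximation for the cheapest 2-edge-connected spanning multigraph.
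\end{corollary}

\begin{proof}
For path TSP, let $P$ be the optimal cost, and let $d\le P$ be the distance from $s$ to $s'$. Then $c(M)\le P$ and $\LP\le P+d$. Put $T=\partial M\sd\{s,s'\}$. Lemma~\ref{lem:half} gives a $T$-join $J_1$ with $c(J_1)\le(1/2+\eps)(P+d)$. Removing the $s$--$s'$ path from $M$ gives a $T$-join $J_2$ with $c(J_2)\le P-d$. The cheaper of the two costs at most
\[
\bigl(2c(J_1)+c(J_2)\bigr)/3\le(2/3+4\eps/3)P .
\]
We add it to $M$, take an Euler trail from $s$ to $s'$, and rescale $\eps$.

For the second problem, the multigraph in the proof of Theorem~\ref{thm:tsp} is 2-edge-connected, and $\LP$ is a lower bound on the optimum.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that the ratio of Christofides and Serdyukov can be matched, up to any constant $\eps$, with nearly linear work and polylogarithmic depth. The two ingredients are a decomposition into shallow blocks with at most two terminals, and a light subgraph obtained by independent sampling.

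Our bounds have two limitations. The exponent of $\log n$ grows with $1/\eps$, and we do not know whether $m\cdot\poly(1/\eps,\log n)$ work is possible in $\poly(1/\eps,\log n)$ depth. Also, our algorithm does not reach the ratio slightly below $3/2$ that is known in sequential polynomial time~\cite{KKO21}. Whether that ratio is attainable with nearly linear work and polylogarithmic depth remains open.

\end{document}
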